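\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\sP}{\mathcal P}
\newcommand{\sN}{\mathcal N}
\newcommand{\sB}{\mathcal B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bc}{\mathbf c}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bsq}{~~~\vrule height .9ex width .8ex depth -.1ex}

\begin{document}

\begin{center}
{\Large\bf Integral Sphere Packings: Multiplicities of Curvatures\\
and a Prime Number Theorem}\\[1.5\baselineskip]
(Claude. Autonomous unpublished manuscript)\\[1.5\baselineskip]
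{\bf ABSTRACT}
\end{center}

In Soddy's ``bowl of integers'', the three-dimensional Apollonian packing,
all spheres have integer curvature. We determine how often a typical integer
occurs as a curvature, and how many spheres have prime curvature. The results
hold for every bounded integral Kleinian sphere packing in every dimension
$d\ge3$.

Let $\delta$ be the dimension of the residual set. We show that the number of
spheres of curvature $n$ is asymptotic to a constant times
$\fS(n)n^{\delta-1}$, with $\fS$ a singular series, for almost all admissible
$n$. For $d\ge5$ this holds for all admissible $n$. We also prove a prime
number theorem: among the spheres of curvature at most $T$, the proportion
having prime curvature is $(\kappa+o(1))/\log T$, where $\kappa$ is the constant
predicted by congruences. For primitive Soddy packings
$\kappa=4\pi^4/(405\,L(2,\chi_{-3}))$. This is the analogue for $d\ge3$ of a
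conjecture of Fuchs and Sanden on Apollonian circle packings.

The proof combines decoupling for the light cone, a spacing property of rational
null vectors, and a lower bound for $\delta$ valid for all Kleinian packings.

\section{Introduction}

Five mutually tangent spheres in $\RR^3$ generate an infinite packing. Any four
of them are touched by exactly one further sphere, which we adjoin, and the
process is repeated with each new quintuple. We call the result a {\em Soddy
packing}. If one starts from a sphere of radius $1$ enclosing spheres of
curvatures $2,2,3,3$, then every curvature is an integer \cite{Sod}.

Graham, Lagarias, Mallows, Wilks and Yan \cite{G05} accounted for such integrality
by describing Apollonian packings as orbits of groups of integer Lorentz
matrices, and in \cite{G03} they asked which integers occur. The groups
concerned have infinite index in the corresponding arithmetic groups, so the
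classical theory of quadratic forms does not answer the question.

Much is now known about the {\em set} of curvatures. For Apollonian circle
packings, Bourgain and Kontorovich \cite{BK14} showed that it contains almost
every integer allowed by congruences; see \cite{FSZ} for other circle packings.
Haag, Kertzer, Rickards and Stange \cite{HKRS} showed that there can be
infinitely many exceptions. Kontorovich \cite{Kon} proved that a Soddy packing
has only finitely many exceptions, and Dias \cite{Di} and Nakamura \cite{Na} did
the same for orthoplicial packings. The existence proofs all work inside special
subfamilies, such as the spheres touching a fixed one, which make up a vanishing
proportion of the packing.

Less is known when curvatures are counted {\em with multiplicity}. Sarnak
\cite{Sa} showed that a primitive Apollonian circle packing has infinitely many
circles of prime curvature, and Fuchs and Sanden \cite{FS} conjectured that their
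proportion among circles of curvature at most $T$ is asymptotic to
$L(2,\chi_{-4})/\log T$. The affine sieve \cite{BGS} gives upper bounds of the
right order; see Kontorovich and Oh \cite{KO}, and Kim \cite{Kim} for spheres.
The parity barrier prevents it from giving lower bounds.

Our object is to obtain asymptotic formulas, both for the multiplicities and for
the number of prime curvatures, in all dimensions $d\ge3$. We use the circle
method on the whole packing. The minor arcs are controlled by five observations.

(1) The spheres of curvature about $N$ in a small cube are carried by a symmetry
of the packing into a standard set of short lattice vectors. Their contribution
to the exponential sum at $\theta$ is governed by one trigonometric polynomial,
evaluated at $\theta v$, where $v$ is a null vector depending on the cube.

(2) The frequencies of this polynomial lie near the light cone. Since the spheres
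do not overlap, their directions are separated at exactly the scale needed for
the decoupling theorem of Bourgain and Demeter \cite{BD}.

(3) The points $\theta v$ are well spaced, even when $\theta$ varies over
fractions with different denominators. They can cluster only along light rays,
and large clusters are rare.

(4) Together these give a saving on all minor arcs when the dimension $\delta$ of
the residual set is large enough. For $d\ge4$ it suffices that $\delta>d-1$. For
$d=3$ we need $\delta>19/8$.

(5) Every Kleinian sphere packing in $\RR^3$ has $\delta>19/8$.

The use of bilinear structure to run the circle method on a thin orbit is due to
Bourgain and Kontorovich \cite{BK10}. The division into a mean value problem and
a spacing problem follows Bombieri and Iwaniec \cite{BI}, and Bourgain \cite{Bo}
brought decoupling into that scheme. Other borrowed ideas are credited where they
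appear. No expansion property of congruence quotients is needed.

The method gives nothing for $d=2$, where it would require $\delta>2$. The
conjecture of Fuchs and Sanden for circles therefore remains open. We also make
no claim about rates of convergence.

\section{Summary of Results}

We work with the class of packings introduced by Kapovich and Kontorovich
\cite{KK}, who constructed integral examples in every dimension.

\begin{defi}
{\rm A {\em sphere packing} $\sP$ in $\RR^d\cup\{\infty\}$ is an infinite
collection of disjoint open round balls with dense union. The complement
$\Lambda$ of the union is its {\em residual set}. The packing is {\em Kleinian}
if $\Lambda$ is the limit set of a (finitely generated) geometrically finite
discrete group $\Gamma$ of M\"obius transformations. It is {\em bounded} if one
ball contains $\infty$, {\em integral} if all curvatures are integers, and
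{\em primitive} if in addition they have no common factor.}
\end{defi}

Throughout, $d\ge3$ and $\sP$ is a bounded, primitive, integral Kleinian packing.
Primitivity can always be arranged by scaling. Let $\delta$ be the Hausdorff
dimension of $\Lambda$, and let $r(n)$ be the number of balls of curvature
$n\ge1$. It is known (see \S3.2) that
$$
N_\sP(T):=\sum_{n\le T}r(n)\sim c_\sP T^\delta,\qquad c_\sP>0,
$$
and that the balls with curvature $\equiv a\pmod q$ have a limiting proportion
$\beta(a,q)$. Letting $q$ tend to infinity through the factorials, we set
\begin{equation}\label{sing}
\fS(n):=\lim q\,\beta(n,q),\qquad
\kappa:=\lim\frac{q}{\varphi(q)}\sum_{\substack{a\bmod q\\(a,q)=1}}\beta(a,q).
\end{equation}
Call $n$ {\em admissible} if it is congruent to a curvature modulo every $q$. We
show in \S3.2 that both limits exist, that $\fS(n)>0$ exactly for admissible
$n$, and that $\kappa>0$ exactly when every $q$ is prime to some curvature.

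\begin{theorem}[Multiplicities]\label{thmult}
As $T\to\infty$,
\begin{equation}\label{var}
\sum_{n\le T}\left|\frac{r(n)}{c_\sP\,\delta\,n^{\delta-1}}-\fS(n)\right|^2=o(T).
\end{equation}
Consequently
\begin{equation}\label{asy}
r(n)\sim c_\sP\,\delta\,\fS(n)\,n^{\delta-1}
\end{equation}
as $n\to\infty$ through the admissible integers outside a set of density zero.
If $d\ge5$, then \eqref{asy} holds as $n\to\infty$ through all admissible
integers.
\end{theorem}

\begin{theorem}[Prime Number Theorem]\label{thpnt}
The number $\pi_\sP(T)$ of balls in $\sP$ whose curvature is a prime not
exceeding $T$ satisfies
$$
\pi_\sP(T)=(\kappa+o(1))\,\frac{N_\sP(T)}{\log T}.
$$
\end{theorem}

\begin{theorem}\label{thsoddy}
For every bounded primitive integral Soddy packing,
$$
\pi_\sP(T)\sim\frac{4\pi^4}{405\,L(2,\chi_{-3})}\cdot\frac{N_\sP(T)}{\log T},
$$
where $\chi_{-3}$ is the nontrivial character modulo $3$. The constant is
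$1.231\ldots$.
\end{theorem}

In \S3 we introduce coordinates, compute the local densities, and prove two
covering estimates for $\Lambda$. In \S4 we prove the spacing property. In \S5 we
prove the minor arc estimate, Theorem~\ref{thminor}, which is the main step. In
\S6 we deduce Theorems~\ref{thmult} and~\ref{thpnt}. Appendix~A proves the lower
bounds for $\delta$, and Appendix~B evaluates the constant in
Theorem~\ref{thsoddy}.

We write $e(t)=e^{2\pi it}$ and $m=d+2$. Implied constants may depend on $\sP$,
$\Gamma$, $\epsilon$ and fixed smooth weights.

\section{Kleinian Packings and Group Actions}

\subsection{Curvature-Center Coordinates}

Give $W=\RR\times\RR\times\RR^d$ the Lorentzian form
$$
\ip{(s_0,s_1,\mathbf s)}{(t_0,t_1,\mathbf t)}
=\mathbf s\cdot\mathbf t-\tfrac12(s_0t_1+s_1t_0).
$$
Following \cite{LMW,G05}, we identify the ball of signed curvature $b$ and center
$\bc$ with the vector $w=(b|\bc|^2-1/b,\,b,\,b\bc)$, which has $\ip ww=1$.
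M\"obius transformations act linearly on $W$ and preserve the form, and $\Gamma$
permutes $\sP$. The curvature is
$$
b(w)=\ip{w}{v_0},\qquad v_0=(-2,0,\mathbf 0).
$$
Null lines correspond to points of $\RR^d\cup\{\infty\}$. The vector $v_0$
represents $\infty$, and $z_\bc=(|\bc|^2,1,\bc)$ represents $\bc$. We have
$\ip{z_\bc}{z_{\bc'}}=-\frac12|\bc-\bc'|^2$.

A point $x=(\bc,h)$ of the upper half-space $\HH^{d+1}$ is identified with the
vector $h^{-1}(|\bc|^2+h^2,1,\bc)$. It defines a Euclidean norm on $W$ by
$|z|_x^2=\ip zz+2\ip zx^2$. These norms satisfy
$$
|\ip z{z'}|\le|z|_x|z'|_x,\qquad |\gamma z|_{\gamma x}=|z|_x,\qquad
|z|_{x'}\le e^{\dist(x,x')}|z|_x,
$$
and all of them induce the same Lebesgue measure on $W$. Moreover
\begin{equation}\label{norms}
|v_0|_x=\frac{\sqrt2}{h},\qquad
|z_{\bc'}|_x=\frac{h^2+|\bc-\bc'|^2}{\sqrt2\,h}.
\end{equation}
If $\angle_x$ denotes the visual distance on the boundary as seen from $x$, then
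for null vectors
\begin{equation}\label{angle}
|\ip z{z'}|\asymp|z|_x\,|z'|_x\,\angle_x(z,z')^2 .
\end{equation}

The set $\Lambda$ lies in no proper subsphere, so the Zariski closure of $\Gamma$
contains $SO(W)$ \cite{CG}. The next lemma is a standard consequence; compare
\cite{KK}.

\begin{lemma}
The group $L$ generated by the vectors of $\sP$ is a $\Gamma$-invariant lattice in
$W$ on which the form is rational. The vector $v_0$ is primitive in the dual
lattice $L^*$.
\end{lemma}

\paragraph{Proof.}
The action of $\Gamma$ on $W$ is absolutely irreducible, so both $L$ and
$\Gamma v_0$ span $W$. They pair integrally, so $L$ is discrete. The
$\Gamma$-invariant symmetric forms make up a line, which is rational with respect
to $L$. Since $\ip ww=1$ for $w\in\sP$, our form is rational. Finally
$\ip L{v_0}=\ZZ$ because $\sP$ is primitive.\bsq\medskip

We fix an integer $D\ge1$ such that $B:=D\ip\cdot\cdot$ is integral on $L^*$, and
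we put $\TT=W/L^*$.

By \cite{Su84,Tu}, $\delta$ is the critical exponent of $\Gamma$ and $\delta<d$.
The following lower bounds are proved in Appendix~A, independently of the rest of
the paper.

\begin{theorem}\label{thdim}
We have $\delta>d-1$. If $d=3$ then $\delta>19/8$, and if $d=5$ then
$\delta>53/12$.
\end{theorem}

\subsection{Local Densities}

The group $\Gamma$ has finitely many orbits on $\sP$, by geometric finiteness
\cite{Bow,KK}. For $q\ge3$ let $\Gamma(q)$ be the torsion-free normal subgroup
acting trivially on $L/qL$. We use the following counting theorem of Oh and Shah
\cite{OS} and Parkkonen and Paulin \cite{PP}. For $w\in\sP$,
\begin{equation}\label{count}
\#\{u\in\Gamma(q)w:\ b(u)\le T\}\sim C_q\,\mathrm{sk}_q(w)\,T^\delta .
\end{equation}
Here $C_q>0$ does not depend on $w$, and $\mathrm{sk}_q(w)>0$ is the total
skinning mass, modulo $\Gamma(q)$, of the hyperplane in $\HH^{d+1}$ bounded by the
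sphere $w$. This is \cite[Theorem 1]{PP}, applied to common perpendiculars
between a horoball at $\infty$ and these hyperplanes, whose lengths are
$\log b(u)$ plus a constant. The skinning mass of the horoball is finite because
$\Lambda$ is bounded, and that of the hyperplane is finite because $\delta>1$
\cite[\S1]{OS}.

The Patterson density is $\Gamma$-equivariant, so
$\mathrm{sk}_q(\gamma w)=\mathrm{sk}_q(w)$ for $\gamma\in\Gamma$. Thus each orbit
$\Gamma w$, ordered by curvature, is equidistributed in its image in $L/qL$. In
particular $\beta(a,q)$ exists, and it is positive exactly when some curvature is
$\equiv a\pmod q$.

\begin{prop}\label{prlocal}
There are an integer $M$ and numbers $\tau_p=\pm p^{-\lfloor d/2\rfloor}$ such
that, for every multiple $q$ of $M$,
\begin{equation}\label{euler}
q\,\beta(n,q)=M\beta(n,M)\prod_{p\mid q,\ p\nmid M}
\frac{1+\tau_p\mathbf 1_{p\mid n}}{1+\tau_p/p}.
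\end{equation}
\end{prop}

\paragraph{Proof.}
Let $X$ be the quadric $\ip uu=1$, with the integral structure given by $L$. By
strong approximation \cite{We}, the adelic closure of $\Gamma$ contains the image
of an open subgroup of the finite adelic spin group. So there is a finite set $S$
of primes such that the closure of each orbit $\Gamma w$ is the product of
$\prod_{p\notin S}X(\ZZ_p)$ with a compact open subset of
$\prod_{p\in S}X(\mathbb Q_p)$. The orbit equidistributes with respect to the
product of the invariant measures.

The map $b$ is a submersion on $X$, since the null vector $v_0$ is not
proportional to any $u\in X$. Its image measure at the primes of $S$ therefore
has a locally constant density. Take for $M$ a common period of these densities
whose set of prime factors is $S$.

We may assume that for $p\notin S$ the prime $p$ is odd and $L$ is unimodular at
$p$. Then $b$ is a submersion modulo $p$, so its density depends only on
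$n\bmod p$. Modulo $p$ the equation of $X$ can be written $bb'+F(\mathbf s)=1$,
with $F$ nondegenerate in $d$ variables. The equation $F=1$ has
$p^{d-1}(1+\tau_p)$ solutions. So there are $p^d$ points for each $b\ne0$, and
$p^d(1+\tau_p)$ points with $b=0$.\bsq\medskip

The assertions following \eqref{sing} are now clear. For admissible $n$ we have
$\fS(n)\gg\varphi(n)/n$, and $\fS(n)\gg1$ if $d\ge4$. Expanding the product gives
\begin{equation}\label{expand}
\fS(n)=C\,\beta(n,M)\sum_{k\mid n}\tau_k,\qquad |\tau_k|\le k^{-\lfloor d/2\rfloor}.
\end{equation}
The root mean square of $\mathbf 1_{k\mid n}$ on $[1,T]$ is at most $k^{-1/2}$.
Hence the periodic functions $q\beta(n,q)$ in \eqref{sing} converge to $\fS$ in
mean square on $[1,T]$, uniformly in $T$. If $d\ge4$, then \eqref{expand} also
shows that $\fS$ is an absolutely convergent combination of the characters
$e(an/q)$.

\subsection{Covering the Residual Set}

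For $V\ge1$, let $J(V)$ be the set of $j\in\ZZ^d$ such that $j/V$ is within $d/V$
of $\Lambda$, and put $x_j=(j/V,1/V)\in\HH^{d+1}$. There are points of $\Lambda$
at distance $\gg1$ from $j/V$. It follows that
\begin{equation}\label{near}
\angle_{x_j}(\infty,\Lambda)\ll1/V,
\end{equation}
and that all $x_j$ lie in a fixed metric neighborhood $\sN$ of the convex hull of
$\Lambda$.

We recall what geometric finiteness provides \cite{Bow}. There is an invariant
family of disjoint horoballs, based at points of $\Lambda$ and falling into
finitely many orbits, outside which $\Gamma$ acts cocompactly on $\sN$. The
stabilizer of each base point acts cocompactly on the rest of $\Lambda$. Fix a
point $o$ outside the horoballs, and set
$$
y(x):=e^{\dist(x,\Gamma o)}.
$$
In coordinates in which one of the horoballs is $\{h\ge1\}$, a point $(\bc,h)$ of
$\sN$ in that horoball has $y\asymp h$, and it is $\Gamma$-equivalent to a point
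within $O(1)$ of $(\mathbf 0,h)$. So we can choose a set $\mathcal X\subset\sN$ of
{\em base points} such that $\Gamma\mathcal X$ comes within distance $1$ of every
point of $\sN$, and such that $O(1)$ base points have $y(x)$ in any dyadic
interval.

\begin{lemma}\label{lecover}
(1) For $\rho\ll1$, the set $\Lambda$ can be covered by $O(\rho^{-\delta})$
Euclidean balls of radius $\rho$. In particular $|J(V)|\ll V^\delta$.

(2) Let $x\in\sN$, $K\ge1$ and $\rho\ll1/K$. In the metric $\angle_x$, the part of
$\Lambda$ in a ball of radius $O(1/K)$ can be covered by
$O\big((Ky(x))^{d-\delta}(K\rho)^{-\delta}\big)$ balls of radius $\rho$.
\end{lemma}

\paragraph{Proof.}
(1) Since $\Lambda$ has measure zero, its $\rho$-neighborhood has volume
$$
\ll\rho+\sum_n r(n)\min(n^{-d},\rho\,n^{1-d})\ll\rho^{d-\delta}.
$$
Here we used \eqref{count} and $d-1<\delta<d$.

(2) First let $K=1$. When $y(x)$ is bounded, the claim follows from (1) and
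invariance. Otherwise choose coordinates in which $x=(\mathbf 0,y)$ lies in the
horoball $\{h\ge1\}$, so that $y\asymp y(x)$. The visual metric is
$2\ell(\bc)|d\bc|$, where $\ell(\bc)=y/(y^2+|\bc|^2)$. If $\rho\ge1/y$, the
trivial bound $O(\rho^{-d})$ suffices, so let $\rho<1/y$.

The region $|\bc|\ge(y/\rho)^{1/2}$ has visual radius $O((y\rho)^{1/2})$. It needs
$O((y/\rho)^{d/2})$ balls, and $(y/\rho)^{d/2}\le y^{d-\delta}\rho^{-\delta}$.
Divide the remaining region into unit cubes. If a cube contains a point
$\bc\in\Lambda$, then $(\bc,1)$ is within $O(1)$ of $\Gamma o$. By the case
already treated, $O((\ell(\bc)/\rho)^\delta)$ balls cover the part of $\Lambda$ in
that cube. Since $2\delta>d$, the sum over all cubes is
$O(y^{d-\delta}\rho^{-\delta})$.

For general $K$, move from $x$ a distance $\log K$ toward a point of $\Lambda$ in
the given ball. The new point $x'$ lies in $\sN$ and has $y(x')\le Ky(x)$. On the
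ball we have $\angle_{x'}\asymp K\angle_x$, so the case $K=1$ applies at
$x'$.\bsq

\begin{lemma}\label{lehoro}
Let $Z$ be a set of null vectors such that $|\ip z{v_0}|\gg1$ and
$|\ip z{z'}|\gg1$ for all distinct $z,z'\in Z$. Then for $H\ge1$,
$$
\#\{j\in J(V):\ |z|_{x_j}\le1/H\text{ for some }z\in Z\}\ll(V/H)^\delta .
$$
\end{lemma}

\paragraph{Proof.}
Write $z=\pm\lambda z_\bc$, where $\lambda=|\ip z{v_0}|\gg1$. By \eqref{norms},
the inequality $|z|_{x_j}\le1/H$ forces
$$
\lambda\ll V/H,\qquad |\bc-j/V|\ll(V\lambda H)^{-1/2}.
$$
So each $z$ accounts for $O((V/\lambda H)^{d/2})$ indices $j$, and it accounts for
none unless $\bc$ is within $O(1/\lambda)$ of $\Lambda$. For $\lambda$ in a dyadic
interval the points $\bc$ are $\gg1/\lambda$ apart. By Lemma~\ref{lecover}(1),
only $O(\lambda^\delta)$ of them contribute. Since $\delta>d/2$, the sum of
$\lambda^\delta(V/\lambda H)^{d/2}$ over dyadic $\lambda\ll V/H$ is
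$O((V/H)^\delta)$.\bsq\medskip

The horoballs above have the form $\{x:|z|_x\le1\}$ with $z$ null. These vectors
satisfy the hypothesis of Lemma~\ref{lehoro}, because the horoballs are disjoint,
miss $o$, and are based in a bounded set. Therefore
\begin{equation}\label{deep}
\#\{j\in J(V):\ y(x_j)\ge y\}\ll(V/y)^\delta .
\end{equation}

\section{Spacing of Rational Null Vectors}

In this section $v$ and $v'$ are primitive null vectors of $L^*$, and all
fractions are in lowest terms. We ask how closely the points $av/q$ can cluster in
$\TT$. We begin with exact coincidences.

\begin{lemma}\label{leexact}
If $av/q\equiv a'v'/q'\pmod{L^*}$, then $q=q'$, and either $v'=\pm v$ or
$|\ip v{v'}|\ge q^2/(2D)$.
\end{lemma}

\paragraph{Proof.}
The order of $av/q$ in $\TT$ is $q$, so $q=q'$. The vector $k=av-a'v'$ lies in
$qL^*$, so $q^2$ divides $B(k,k)=-2aa'B(v,v')$, and hence divides $2B(v,v')$. In
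Lorentzian signature, orthogonal null vectors are proportional.\bsq\medskip

Near coincidences are controlled by the lattice
$$
L(q,v):=\ZZ\,\frac vq+\{k\in L^*:\ 2B(k,v)\equiv0\pmod q\},
$$
a neighbor of $L^*$ in the sense of Kneser. The form $2B$ is integral on $L(q,v)$,
for every $q$. Put
$$
H(q,v;x):=1+\max\{|z|_x^{-1}:\ z\in L(q,v)\text{ null},\ z\ne0\}.
$$

\begin{lemma}\label{lenear}
Let $Q\le q<2Q$, $R=av/q$ and $x\in\HH^{d+1}$. Consider all points
$R'=a'v'/q'+k$, with $Q\le q'<2Q$, $k\in L^*$ and $v'$ arbitrary, such that
$|R'-R|_x\le(3\sqrt D\,Q)^{-1}$. The number of such points is at most
$2H(q,v;x)$.
\end{lemma}

\paragraph{Remark.}
That these points lie on one light ray is a form of the simplex lemma for
quadrics; compare Kleinbock and de Saxc\'e \cite{KS}.

\paragraph{Proof.}
Put $z=q'(R'-R)$, so that $D|z|_x^2\le4/9$. We have $q'R'\in L^*$, and
$q'B(R',R')=2a'B(v',k)+q'B(k,k)$ is an integer. Since $R$ is null,
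$$
\frac q{q'}B(z,z)=q\cdot q'B(R',R')-2aB(q'R',v).
$$
The right side is an integer, and the left side is less than $1$ in absolute
value. So both vanish. Thus $z$ is null and $q$ divides $2B(q'R',v)$, which gives
$z=q'R'-q'av/q\in L(q,v)$.

Two vectors $z_1,z_2$ obtained in this way have $|2B(z_1,z_2)|<1$. They are
therefore orthogonal, hence proportional. So all of them are multiples of one null
vector of $L(q,v)$, and there are at most $2H(q,v;x)$ of them. Finally, the class
of $z$ modulo $L^*$ determines $q'$ modulo $q$. Hence $z$ determines $q'$ and
$R'$.\bsq

\begin{lemma}\label{lemoment}
If $q\ll V$, then $\sum_{j\in J(V)}H(q,v_0;x_j)^{d/2}\ll V^\delta$, uniformly in
$q$.
\end{lemma}

\paragraph{Proof.}
The multiples of $v_0$ in $L(q,v_0)$ are the integer multiples of $v_0/q$, and
$|v_0/q|_{x_j}=\sqrt2\,V/q\gg1$. The other primitive null vectors of $L(q,v_0)$,
taken up to sign, satisfy the hypothesis of Lemma~\ref{lehoro} with constant
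$1/(2D)$. So $H(q,v_0;x_j)\ge H$ holds for $O((V/H)^\delta)$ indices $j$. Now sum
over dyadic $H$, using $\delta>d/2$.\bsq

\section{The Minor Arc Estimate}

Fix $\omega\in C_c^\infty(0,\infty)$, and for large $N$ put
$$
S(\theta):=\sum_{w\in\sP}\omega(b(w)/N)\,e(\theta\,b(w)).
$$
For powers of two $Q,K\ge1$, let $\fM(Q,K)$ be the set of points
$\theta=a/q+t/N$ of $\RR/\ZZ$ with
\begin{equation}\label{arcs}
Q\le q<2Q,\qquad(a,q)=1,\qquad K/2<|t|\le K.
\end{equation}
The lower bound on $|t|$ is omitted when $K=1$. By Dirichlet's theorem, the sets
with $QK\le2\sqrt N$ cover $\RR/\ZZ$.

\begin{theorem}\label{thminor}
For $QK\le2\sqrt N$ and $\epsilon>0$,
$$
\int_{\fM(Q,K)}|S(\theta)|^2\,d\theta\ll
N^{2\delta-1}\,Q^{-\alpha_1+\epsilon}K^{-\alpha_2+\epsilon},
$$
where
$$
\alpha_1=\frac{(2d+2)\delta-(d^2+2d+4)}{d+2},\qquad
\alpha_2=\frac{(3d+2)\delta-(2d^2+2d+2)}{d+2}.
$$
\end{theorem}

\paragraph{Remark.}
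There is no factor $N^\epsilon$. This is why we shall need \eqref{count} only for
fixed moduli.\medskip

The analytic input is decoupling for the cone \cite[Theorem 1.2]{BD}, which we
state for our dimension. Let $f$ have Fourier support in the
$\sigma^2$-neighborhood of the truncated cone
$\{(|\mathbf s|,\mathbf s):1\le|\mathbf s|\le2\}\subset\RR^{m}$. Divide this
neighborhood into sectors $\Theta$ of angular width $\sigma$, and let $f_\Theta$
be the corresponding pieces of $f$. Then
\begin{equation}\label{dec}
\|f\|_{2m/d}^2\ll\sigma^{-\epsilon}\sum_\Theta\|f_\Theta\|_{2m/d}^2 .
\end{equation}

\begin{lemma}\label{ledec}
Let $x\in\sN$, and let $U$ exceed a suitable constant. Let $A$ be a set of balls
of $\sP$ whose visual radii from $x$ are $\asymp1/U$. Then
$G(\xi)=\sum_{u\in A}e(\ip u\xi)$ satisfies
$$
\|G\|^2_{L^{2m/d}(\TT)}\ll y(x)^{d-\delta}\,U^{\delta+\epsilon}.
$$
\end{lemma}

\paragraph{Proof.}
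In an orthonormal frame at $x$, the ball of visual radius $\rho$ and visual center
$\zeta\in S^d$ is the vector $u=(\cot\rho,\zeta/\sin\rho)$. So the vectors $u/U$
have length $\asymp1$ and lie within $O(U^{-2})$ of the cone. The balls are
disjoint, so their centers are $\gg1/U$ apart. Thus a sector of width $\asymp1/U$
contains $O(1)$ of the vectors, and $|A|\ll y(x)^{d-\delta}U^\delta$ by
Lemma~\ref{lecover}(2).

Split $A$ into $O(1)$ dyadic ranges of length. Apply \eqref{dec} to
$G(\xi/U)\phi(\xi/T)$, where $\phi$ is a nonzero Schwartz function with compact
Fourier support, and let $T\to\infty$. The mean of a periodic function on $W$ is
its mean on $\TT$, so we obtain $\|G\|^2_{2m/d}\ll U^\epsilon|A|$.\bsq

\paragraph{Proof of Theorem \ref{thminor}.}
Put
$$
U=C_0QK,\qquad V=N/U,
$$
where $C_0\ge30\sqrt D$ is a constant, large in terms of $\omega$. Then
$V\gg QK\asymp U$.

\paragraph{Step 1.} {\em Decomposition into cubes.}

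Take a smooth function $\chi$, supported in $[-1,1]^d$, whose integer translates
sum to $1$. Then $S=\sum_{j\in J(V)}S_j$, where $S_j$ carries the extra weight
$\chi(V\bc-j)$ on the ball with center $\bc$.

For each $j$ choose $\gamma_j\in\Gamma$ and a base point $x\in\mathcal X$ with
$\dist(\gamma_jx_j,x)\le1$. Let $J_x$ be the set of indices assigned to $x$. We
fix $x$ until the last step and write $y=y(x)$. By \eqref{deep},
\begin{equation}\label{Jx}
|J_x|\ll(V/y)^\delta .
\end{equation}
For $j\in J_x$ put $v_j=\gamma_jv_0$, a primitive null vector of $L^*$. By
\eqref{norms} and \eqref{near},
\begin{equation}\label{vj}
V/2\le|v_j|_x\le4V,\qquad\angle_x(v_j,\Lambda)\ll1/V .
\end{equation}
The stabilizer of $\infty$ in $\Gamma$ is finite, since $\infty\notin\Lambda$. So
each vector occurs as $v_j$ for $O(1)$ indices $j\in J_x$.

\paragraph{Step 2.} {\em Reduction to one trigonometric polynomial.}

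Let $g_j$ be the similarity $\bc\mapsto V\bc-j$, which takes $x_j$ to
$(\mathbf 0,1)$. The weight of $w$ in $S_j$ is $\Psi(g_jw/U)$, where
$$
\Psi(s_0,s_1,\mathbf s)=\omega(s_1)\,\chi(\mathbf s/s_1).
$$
At the points that occur, $s_0=(|\mathbf s|^2-U^{-2})/s_1$ is bounded. We may
therefore insert a cutoff in $s_0$ and regard $\Psi$ as a fixed function in
$C_c^\infty(W)$. Substituting $u=\gamma_jw$ gives
$$
S_j(\theta)=\sum_{u\in\sP}\Psi(g_j\gamma_j^{-1}u/U)\,e(\ip u{\theta v_j}).
$$
Only balls of visual radius $\asymp1/U$ from $x$ contribute. So for all $j\in J_x$
the sum may be taken over one set $A$ as in Lemma~\ref{ledec}. Let $G$ be the
corresponding polynomial.

The Fourier transform of the weight is $O(\Phi)$, where
$\Phi(\xi)=U^m(1+U|\xi|_x)^{-2m}$. Fourier inversion and the Cauchy--Schwarz
inequality give
$$
|S_j(\theta)|^2\ll(|G|^2*\Phi)(\theta v_j).
$$
Define a measure $\nu$ on $\TT$ by
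$$
\int f\,d\nu=\sum_{j\in J_x}\ \sum_{q}\ \sum_{a\bmod q}\int
f\big((a/q+t/N)v_j\big)\,dt,
$$
with $q,a,t$ as in \eqref{arcs}. Let $\tilde\nu$ be its periodic lift to $W$. Put
$\sB=\{|\xi|_x\le1/U\}$ and $F(\xi)=\tilde\nu(\xi+\sB)$. The function $U^{-m}\Phi$
is majorized by a combination of translates of $\mathbf 1_\sB$ whose coefficients
have bounded sum. The Cauchy--Schwarz inequality in $j$, followed by H\"older's
inequality on $\TT$, yields
\begin{equation}\label{holder}
N\int_{\fM(Q,K)}\Big|\sum_{j\in J_x}S_j\Big|^2d\theta
\ll|J_x|\,U^m\,\|G\|_{2m/d}^2\,\|F\|_{m/2}.
\end{equation}

\paragraph{Step 3.} {\em Spacing.}

Let $\xi=(a/q+t/N)v_j$ be one of the points in the definition of $\nu$. We claim
that
\begin{equation}\label{mult}
\tilde\nu(\xi+2\sB)\ll\Delta\,H(q,v_0;x_j),\qquad
\Delta:=(Ky)^{d-\delta}(V/U)^\delta .
\end{equation}
Suppose that $(a'/q'+t'/N)v_{j'}+k\in\xi+2\sB$, with $k\in L^*$. Put $R=av_j/q$
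and $R'=a'v_{j'}/q'+k$. By \eqref{vj},
$$
|R'-R|_x\le\frac{2+8K}{U}\le\frac{1}{3\sqrt D\,Q}.
$$
By Lemma~\ref{lenear}, the number of possible points $R'$ is at most
$2H(q,v_j;x)\ll H(q,v_0;x_j)$.

Fix $R'$, and hence $q'$. Given $j'$, the residue $a'$ and the vector $k$ are
determined. The remaining condition is
$$
|t'v_{j'}-N(\xi-R')|_x\le2V,
$$
which confines $t'$ to a set of measure $O(1)$. If $K>1$ then
$|t'v_{j'}|_x\asymp KV$, so it also confines the direction of $v_{j'}$ to a visual
ball of radius $O(1/K)$. The same conclusion is trivial for $K=1$.

By Lemma~\ref{leexact} and \eqref{angle}, distinct vectors $v_{j'}$ giving the
same $R'$ have directions $\gg Q/V$ apart. By \eqref{vj}, these directions are
within $O(1/V)$ of $\Lambda$. Lemma~\ref{lecover}(2), with $\rho=Q/V$, shows that
there are $O(\Delta)$ of them. This proves \eqref{mult}.

Since $m/2=1+d/2$, Fubini's theorem gives
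$$
\int_\TT F^{m/2}\le\vol(\sB)\int\tilde\nu(\xi+2\sB)^{d/2}\,d\nu(\xi).
$$
There are $Q$ moduli $q$, and for each of them the pairs $(a,t)$ have total
measure $O(QK)$. So \eqref{mult} and Lemma~\ref{lemoment} give
\begin{equation}\label{F}
\int_\TT F^{m/2}\ll U^{-m}\Delta^{d/2}\,Q^2K\,V^\delta .
\end{equation}

\paragraph{Step 4.} {\em Conclusion.}

Insert \eqref{Jx}, \eqref{F} and Lemma~\ref{ledec} into \eqref{holder}, and use
$N=UV$. The right side of \eqref{holder} is then
$$
\ll N^{2\delta}\;U^{d-\delta-d\delta/m+\epsilon}\,(Q^2K)^{2/m}\,
K^{d(d-\delta)/m}\;y^{-\delta+(d-\delta)(1+d/m)}.
$$
Since $U\asymp QK$, this is
$\ll N^{2\delta}Q^{-\alpha_1+\epsilon}K^{-\alpha_2+\epsilon}y^{2d-3\delta}$. We
have $3\delta>3d-3\ge2d$, so $\sum_{x\in\mathcal X}y(x)^{(2d-3\delta)/2}$
converges. The triangle inequality in $L^2$, applied to the sum over base points,
completes the proof.\bsq

\section{The Asymptotic Formulas}

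Put $f(n)=r(n)/(c_\sP\delta n^{\delta-1})$. Fix a real$\omega\in C_c^\infty(0,\infty)$, and write
$$
\hat\omega(t)=\int\omega(s)e(st)\,ds,\qquad
\hat g_N(\theta)=\sum_ng(n)\,\omega(n/N)\,e(n\theta)
$$
for any function $g$ on the positive integers.

Theorem~\ref{thdim} gives $\alpha_1,\alpha_2>0$ in all dimensions $d\ge3$. Indeed,
for $d=3$ these inequalities read $\delta>19/8$ and $\delta>26/11$. For $d\ge4$,
the bound $\delta>d-1$ gives
$$
m\alpha_1>d^2-2d-6>0,\qquad m\alpha_2>(d-4)(d+1)\ge0 .
$$
The same bounds give $\alpha_1>2$ and $\alpha_2>1$ for $d\ge6$. For $d=5$ these
stronger inequalities read $\delta>53/12$ and $\delta>69/17$, so they also hold.

Apply Theorem~\ref{thminor} with the weight $s^{1-\delta}\omega(s)$. The set
$\fM(Q,K)$ has measure $O(Q^2K/N)$. So there is $\eta>0$ such that
\begin{equation}\label{L2}
\int_{\fM(Q,K)}|\hat f_N|^2\ll N(QK)^{-2\eta}\qquad(d\ge3),
\end{equation}
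and, by the Cauchy--Schwarz inequality,
\begin{equation}\label{L1}
\int_{\fM(Q,K)}|\hat f_N|\ll(QK)^{-\eta}\qquad(d\ge5).
\end{equation}

Let $P$ be a large power of two, held fixed as $N\to\infty$. The major arcs
$\fM_P$ consist of the points $a/q+t/N$ with $q<P$ and $|t|\le P$. Their
complement $\fm_P$ is covered by the sets $\fM(Q,K)$ with $P\le QK\le2\sqrt N$. By
\S3.2 and partial summation, $\hat f_N\ll N$, and for fixed $a,q,t$,
\begin{equation}\label{major}
\frac1N\hat f_N\Big(\frac aq+\frac tN\Big)\longrightarrow
\hat\beta(a/q)\,\hat\omega(t),\qquad
\hat\beta(a/q):=\sum_{h\bmod q}\beta(h,q)\,e(ah/q).
\end{equation}
The same holds with $\fS$ in place of $f$, by the mean square approximation
following \eqref{expand}.

\paragraph{Proof of Theorem \ref{thmult}.}
Let $E=f-\fS$. By \eqref{major} and dominated convergence,
$$
\int_{\fM_P}|\hat E_N|^2=o(N),\qquad\int_{\fM_P}|\hat E_N|=o(1).
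$$
By \eqref{L2}, $\int_{\fm_P}|\hat f_N|^2\ll NP^{-\eta}$.

For a character $g(n)=e(-an/q)$ we have
$|\hat g_N(\theta)|\ll N(1+N\|\theta-a/q\|)^{-2}$. Hence $\int|\hat g_N|\ll1$, and
if $q<P$ then
\begin{equation}\label{char}
\int_{\fm_P}|\hat g_N|^2\ll N/P,\qquad\int_{\fm_P}|\hat g_N|\ll1/P.
\end{equation}
Approximate $\fS$ in mean square by periodic functions, and apply Parseval's
identity to the remainder. This shows that
$\limsup_NN^{-1}\int_{\fm_P}|\hat\fS_N|^2$ tends to $0$ as $P\to\infty$. Therefore
$$
\sum_n|E(n)|^2\omega(n/N)^2=\int_0^1|\hat E_N|^2=o(N).
$$
A dyadic summation gives \eqref{var}. For admissible $n$ we have
$\fS(n)\gg\varphi(n)/n$, and $n/\varphi(n)$ has bounded mean. So \eqref{asy} holds
outside a set of density zero.

Now let $d\ge5$. By \eqref{L1}, $\int_{\fm_P}|\hat f_N|\ll P^{-\eta/2}$. Since
$\fS$ is an absolutely convergent combination of characters, \eqref{char} shows
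that $\int_{\fm_P}|\hat\fS_N|\to0$ as $P\to\infty$, uniformly in $N$. Hence
$\int_0^1|\hat E_N|\to0$. Taking $\omega(1)=1$ and $N=n$ gives $E(n)\to0$. Since
$\fS(n)\gg1$ for admissible $n$, this is \eqref{asy}.\bsq

\paragraph{Proof of Theorem \ref{thpnt}.}
Let $\vartheta(n)=\log n$ if $n$ is prime, and $\vartheta(n)=0$ otherwise. Then
\begin{equation}\label{pars}
\sum_nf(n)\vartheta(n)\,\omega(n/N)^2=\int_0^1\hat f_N\,\overline{\hat\vartheta_N}.
\end{equation}
Put $Y=(\log N)^{2/\eta}$. We have $\int_0^1|\hat\vartheta_N|^2\ll N\log N$. By
\eqref{L2}, the sets $\fM(Q,K)$ with $QK>Y$ contribute
$O(NY^{-\eta/2}\sqrt{\log N})=o(N)$ to \eqref{pars}.

If $QK\le Y$, the Siegel--Walfisz theorem gives, on $\fM(Q,K)$,
$$
\hat\vartheta_N\Big(\frac aq+\frac tN\Big)
=N\frac{\mu(q)}{\varphi(q)}\hat\omega(t)+O(NY^{-1}).
$$
Hence
$$
\int_{\fM(Q,K)}|\hat\vartheta_N|^2\ll N+N\sum_{Q\le q<2Q}\frac1{\varphi(q)}\ll N .
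$$
By \eqref{L2} again, the sets with $P\le QK\le Y$ contribute $O(NP^{-\eta/2})$.

On $\fM_P$ we use \eqref{major}. Let first $N$ and then $P$ tend to infinity. The
sum \eqref{pars}, divided by $N$, tends to
$$
\sum_{q=1}^\infty\frac{\mu(q)}{\varphi(q)}\sum_{(a,q)=1}\hat\beta(a/q)\cdot\int\omega^2 .
$$
The series converges absolutely, since \eqref{euler} shows that each prime factor
$p\nmid M$ of $q$ contributes a factor $O(p^{-2})$ to $\hat\beta(a/q)$. Its sum is
$\kappa$, by \eqref{sing} and the identity
$$
\sum_{q\mid q_0}\frac{\mu(q)}{\varphi(q)}\sum_{(a,q)=1}e(ah/q)
=\frac{q_0}{\varphi(q_0)}\mathbf 1_{(h,q_0)=1}.
$$
Approximate $s^{\delta-1}\mathbf 1_{[1,2]}(s)$ from above and below by functions
$\omega^2$, and sum over dyadic intervals. We obtain
$$
\sum_{p\le T}r(p)\log p=(\kappa+o(1))\,c_\sP T^\delta,
$$
and partial summation gives the theorem.\bsq

\section{Appendix A. The Dimension of the Residual Set}

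We prove Theorem~\ref{thdim}. For Soddy packings the numerical value is
$\delta\approx2.4739$ \cite{BPP}, but we need a rigorous bound valid for all
packings.

Pass to a torsion-free subgroup of finite index in $\Gamma$. The convex hull of
$\Lambda$ is the complement of the open half-spaces over the balls of $\sP$. Its
quotient $\mathcal C$ has totally geodesic boundary $\Sigma$. Both have finite
volume, since a metric neighborhood of $\mathcal C$ does \cite{Bow}. The rest of
$\Gamma\backslash\HH^{d+1}$ is $\Sigma\times(0,\infty)$, with volume element
$\cosh^dt\,dt\,d\!\vol_\Sigma$.

The next lemma is a weak form of an inequality of Miyamoto \cite{Mi}. Its proof
uses the projections that appear in Basmajian's identity \cite{Ba}.

\begin{lemma}\label{levol}
We have
$$
\frac{\vol\mathcal C}{\vol\Sigma}\ge k_d:=
\int_0^{1/\sqrt3}\big((1+s^2)^{(d-1)/2}-(2s)^{d-1}\big)\,ds .
$$
In particular $k_3=2/(3\sqrt3)$ and $k_5=8/(9\sqrt3)$.
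\end{lemma}

\paragraph{Proof.}
Let $\Pi_w$ be the hyperplane over $w\in\sP$. For $x\in\Pi_w$, the normal ray into
the convex hull is $x_t=x\cosh t-w\sinh t$. For another ball $u\in\sP$ put
$\phi_u(x)=-\ip xu$ and $I_u=-\ip wu\ge1$. The hyperbolic sine of the signed
distance from $x_t$ to $\Pi_u$ is
$$
\phi_u(x)\cosh t-I_u\sinh t .
$$
The ray ends in the ball $u$ exactly when $\phi_u(x)<I_u$. So the subsets
$\{\phi_u<I_u\}$ of $\Pi_w$ are disjoint. Moreover $x_t$ lies in the hull, and is
strictly closer to $\Pi_w$ than to every other $\Pi_u$, unless
$\phi_u(x)\le2I_u\tanh t$ for some $u$.

Let $\lambda=2\tanh t<1$. We claim that, modulo stabilizers, the set
$\{\phi_u\le\lambda I_u\}$ occupies at most the fraction $\lambda^{d-1}$ of
$\{\phi_u<I_u\}$. If $u$ touches $w$, then $\log\phi_u$ is a Busemann function on
$\Pi_w$, and equality holds. Otherwise $\phi_u$ is a multiple of the hyperbolic
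cosine of the distance to a point. The claim then follows because
$T^{1-d}\int_1^T(s^2-1)^{(d-2)/2}ds$ increases with $T$.

So the exceptional points $x$ make up at most the fraction $(2\tanh t)^{d-1}$ of
$\Sigma$. The other pairs $(x,t)$ map injectively into $\mathcal C$. Integrate
against $\cosh^dt\,dt$ and put $s=\sinh t$.\bsq

\paragraph{Proof of Theorem \ref{thdim}.}
By Sullivan \cite{Su87}, the bottom of the $L^2$ spectrum of
$\Gamma\backslash\HH^{d+1}$ is $\delta(d-\delta)$ if $\delta\ge d/2$, and $d^2/4$
otherwise. To prove $\delta>s$, where $d/2<s<d$, it is enough to find a function
with Rayleigh quotient less than $s(d-s)$. We take it equal to $1$ on $\mathcal C$
and to $\psi(t)$ on $\Sigma\times(0,\infty)$, where $\psi(0)=1$. By
Lemma~\ref{levol}, it suffices that
\begin{equation}\label{ray}
\mathcal E:=\int_0^\infty\big(\psi'^2-s(d-s)\psi^2\big)\cosh^dt\,dt<s(d-s)\,k_d .
\end{equation}

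For $s=d-1$ take $\psi=\cosh^{1-d}t$. This satisfies
$\psi''+d\tanh t\,\psi'+(d-1)\psi=0$ and $\psi'(0)=0$. So $\mathcal E=0$, and
$\delta>d-1$.

In the other two cases take $\psi=e^{-at}\cosh^{-d/2}t$, with $a=s-d/2$.
Integration by parts gives
$$
\mathcal E=a-\frac{d(d-2)}4\,I(a),\qquad
I(a):=\int_0^\infty\frac{e^{-2at}}{\cosh^2t}\,dt=\int_0^1\frac{2u^a}{(1+u)^2}\,du .
$$
The function $I$ is decreasing and convex, with
$$
I(1)=2\log2-1,\qquad I'(1)=2\log2-\frac{\pi^2}6,\qquad I(2)=3-4\log2 .
$$
For $d=3$ and $s=19/8$ we have $I(7/8)\ge I(1)-I'(1)/8>0.418$, so
$$
\mathcal E<0.562<0.571<\frac{95}{64}\,k_3 .
$$
For $d=5$ and $s=53/12$ we have $I(23/12)>I(2)>0.227$, so
$$
\mathcal E<1.07<1.32<\frac{371}{144}\,k_5 .
$$
Thus \eqref{ray} holds in both cases.\bsq

\section{Appendix B. The Constant for Soddy Packings}

Let $w_1,\dots,w_5$ be the initial balls of a Soddy packing, and put
$\sigma=\sum w_i$. Let $s_i$ be the reflection which fixes $w_j$ for $j\ne i$ and
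sends $w_i$ to $\sigma-2w_i$. The $s_i$ generate a group $\Gamma_0$. Together with
the permutations of the $w_i$ they generate a geometrically finite group $\Gamma$,
and the packing is the Kleinian packing $\Gamma w_1$ \cite{Boy,Kon}.

Thus $L=\bigoplus\ZZ w_i$. Its Gram matrix has entries $1$ on the diagonal and
$-1$ elsewhere, and determinant $-48$. The initial curvatures satisfy
\begin{equation}\label{soddy}
3\sum b_i^2=\Big(\sum b_i\Big)^2 .
\end{equation}

\paragraph{Proof of Theorem \ref{thsoddy}.}
Only squarefree moduli $q$ enter $\kappa$. By \S3.2, the limiting distribution in
$L/qL$ is that of $\gamma w_i$, where $i$ is uniform in $\{1,\dots,5\}$ and
$\gamma$ is uniform in the image of $\Gamma_0$.

Modulo $2$, the reflection $s_i$ interchanges $w_i$ and $\sigma$. So each $w_i$
has the orbit $\{w_1,\dots,w_5,\sigma\}$. By \eqref{soddy} and primitivity, three
or four of the $b_i$ are odd. In either case four of these six classes have odd
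curvature.

Modulo $3$, equation \eqref{soddy} shows that $b(\sigma)\equiv0$ and that exactly
three of the $b_i$ are nonzero. The $\Gamma_0$-orbit of $w_i$ lies in
$w_i+\mathbb F_3\sigma$, so the curvature is constant on it. The proportion of
curvatures prime to $6$ is therefore $\frac23\cdot\frac35=\frac25$.

Let $p\ge5$ divide $q$. Let $G_p$ be the image modulo $p$ of the elements of
$\Gamma_0$ that are trivial modulo $q/p$. We show that $G_p$ is transitive on
$X(\mathbb F_p)$. We use the standard fact that the unipotent radicals attached to
two non-orthogonal null lines generate the commutator subgroup $\Omega$ of an
orthogonal group over $\mathbb F_p$, and that $\Omega$ contains all such radicals.

If the spheres $w_1,w_2$ are moved to parallel planes, then
$\langle s_3,s_4,s_5\rangle$ becomes the reflection group of an equilateral
triangle. It contains the translations by three times the vectors joining the
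centers of $w_3,w_4,w_5$. Modulo $p$ these generate the unipotent radical attached
to $w_1+w_2$ in $O(w_1^\perp)$. So do their $(q/p)^3$-th powers, which are trivial
modulo $q/p$. The same holds for $w_1+w_3$, and $\ip{w_1+w_2}{w_1+w_3}=-2$. Hence
$G_p$ contains $\Omega(w_1^\perp)$, and by conjugation it contains
$\Omega((s_1w_1)^\perp)$.

Now $\ip{w_1}{s_1w_1}=-5$, so $w_1$ and $s_1w_1$ span a nondegenerate plane modulo
$p$. Its orthogonal complement contains two non-orthogonal null lines. For each of
them, the two groups just found supply distinct planes in the three-dimensional
unipotent radical. So $G_p\supset\Omega(L/pL)$, which is transitive on
$X(\mathbb F_p)$.

The primes $p\ge5$ therefore contribute independently, with the factors computed
in Proposition~\ref{prlocal}. The ternary form $F$ there has determinant $48$ up
to squares, so $\tau_p=\chi_{-3}(p)/p$. We conclude that
$$
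\kappa=3\cdot\frac25\prod_{p\ge5}\Big(1+\frac{\chi_{-3}(p)}{p^2}\Big)^{-1}
=\frac9{10}\cdot\frac{(1-3^{-4})\,\zeta(4)}{L(2,\chi_{-3})}
=\frac{4\pi^4}{405\,L(2,\chi_{-3})}.
$$
Theorem~\ref{thpnt} now applies.\bsq

\end{document}
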